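# The Grötzsch problem for Korányi rings and the sharp Hölder exponent in the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Heisenberg radial stretch minimizes the maximal distortion between Korányi rings, and that the sharp Hölder exponent of a $K$-quasiconformal map is $K^{-1/2}$. Both results hold for arbitrary quasiconformal maps when $K$ is below an absolute constant $K_0>1$. They hold for every $K$ among locally uniform limits of smooth contact embeddings. The proof is a length–area argument on a single surface, in which an inequality from contact topology replaces the change of variables formula. We also show that for every $K>1$ the radial stretch is not extremal for higher integrability.

## 1. Introduction

Let $\mathbb H=\mathbb C\times\mathbb R$ be the Heisenberg group, with contact form $\omega=dt+2\operatorname{Im}(\bar z\,dz)$, gauge $N(z,t)=(|z|^4+t^2)^{1/4}$ and distance $d(q,q')=N(q^{-1}q')$. As in Tang [T], a quasiconformal map is *$K$-quasiconformal* ($K$-qc) if the ratio of the singular values of its horizontal derivative $D_Hf$ is at most $K$ almost everywhere. Put $\mathcal R(L)=\{1<N<e^L\}$.

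### What was known

Grötzsch's problem asks for the least $K$ for which there is a $K$-qc homeomorphism $\mathcal R(L)\to\mathcal R(kL)$.

For $k<1$, Balogh, Fässler and Platis [BFP] constructed a *radial stretch* $f_k$, with $N\circ f_k=N^k$ and distortion $k^{-2}$. They proved that it minimizes a mean distortion, and that it minimizes the maximal distortion among sphere-preserving maps. Without that restriction the modulus method gives only $K\ge k^{-3/2}$. Platis's surface modulus method for $C^2$ maps [P] does not improve this bound.

The same gap occurs for Hölder continuity. The capacity estimates of Korányi and Reimann [KR] give the exponent $K^{-2/3}$, while $f_k$ excludes exponents above $K^{-1/2}$. To my knowledge neither gap had been closed for any $K>1$, even as an a priori estimate for smooth maps.

The stretch also shows that the critical exponent for the local integrability of $D_Hf$ is at most $4/(1-K^{-1/2})$. In the plane, the corresponding bound is sharp by Astala's theorem [A].

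### Results

Call an embedding $f:\Omega\to\mathbb H$ *approximable* if on each compact subset it is a uniform limit of $C^\infty$ contact embeddings defined near that subset. No bound is required on the distortion or the derivatives of the approximating maps.

**Theorem A.** Let $f$ be an approximable $K$-qc map defined near $\{e^{s_0}\le N\le e^{s_1}\}$, where $s_0<s_1$. Suppose that $N\circ f\le e^{\sigma_0}$ on the inner boundary sphere and $N\circ f\ge e^{\sigma_1}$ on the outer one. Then
$$\sigma_1-\sigma_0\le\sqrt K\,(s_1-s_0).$$

**Theorem B.** There is an absolute constant $K_0>1$ such that every $K_0$-qc map is approximable. Every $C^2$ contact diffeomorphism is approximable. The class of approximable embeddings is closed under composition and inversion, and contains every embedding that is a locally uniform limit of its members.

**Corollary 1 (Grötzsch problem).** Let $k,L>0$. Every approximable $K$-qc homeomorphism $\mathcal R(L)\to\mathcal R(kL)$ satisfies $K\ge\max(k^2,k^{-2})$, and $f_k$ attains this bound. If $\max(k^2,k^{-2})\le K_0$, then $f_k$ is extremal among all quasiconformal homeomorphisms between these rings.

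Competitors need not preserve spheres or the vertical axis.

**Corollary 2 (sharp Hölder exponent).** Let $f:\Omega\to\mathbb H$ be $K$-qc. Assume that $K\le K_0$, or that $f$ is approximable. There is $C=C(K)$ such that, if $B(q,C\rho)\subset\Omega$ and $q'\in B(q,\rho)$, then
$$d(f(q),f(q'))\le C\operatorname{diam}f(B(q,\rho))\left(\frac{d(q,q')}{\rho}\right)^{1/\sqrt K}.$$
The exponent is best possible for every $K$.

**Theorem C.** For every $K>1$ there are a $K$-qc homeomorphism $f$ of $\mathbb H$ and an exponent $\nu<4/(1-K^{-1/2})$ such that $|D_Hf|\notin L^\nu_{\rm loc}$.

Thus, in contrast to the plane, the sharp Hölder exponent cannot be recovered from sharp integrability by Sobolev embedding.

**Scope.** The constant $K_0$ comes from compactness and is not explicit. The quasiconformal flows of [KR] are approximable, since they factor into maps of small distortion. I do not know whether every quasiconformal map is approximable. If non-approximable ones exist, they have $K>K_0$ and Theorem A does not cover them.

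### Method

The starting point is Tang's proof of extremality on CR circle bundles over tori [T, Theorem 4.2]. He takes a Legendrian foliation along which the candidate map stretches extremally, bounds the length of each image leaf, and averages over the leaves with Hölder's inequality. The estimate closes because $\int\lambda^2$ is the volume of the image, where $\lambda=\det D_Hf$.

This is sharp for maps of constant distortion, but $f_k$ attains its maximal distortion only on the plane $t=0$. We therefore run the argument on a single surface close to that plane, with $\int\lambda$ in place of $\int\lambda^2$.

The image surface may fold, and then no change of variables formula bounds $\int|\lambda|$. We show that one can nevertheless select sheets on which the required bound holds. This is a relative of the graph selectors of Sikorav and Chaperon, and of the symplectic camel theorem [V, B]. We prove it by the microlocal sheaf methods of Tamarkin and of Guillermou, Kashiwara and Schapira [GKS].

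## 2. Preliminaries

We use the following standard facts [Pa, KR, HK, C].

* **(Q1)** A $K$-qc map is Pansu differentiable a.e., and is absolutely continuous on almost every leaf of a smooth horizontal fibration. Its inverse is $K$-qc. Both maps preserve null sets.
* **(Q2)** A $K$-qc map on $B(q,C(K)\rho)$ is quasisymmetric on $B(q,2\rho)$, with control depending only on $K$. A nonconstant locally uniform limit of $K$-qc maps is $K$-qc.
* **(Q3)** A $1$-qc embedding $\mathbb H\to\mathbb H$ is a similarity.

We also use a consequence of invariance of domain.

* **(D)** If $U$ is bounded and open and $g$ embeds $\overline U$, then a connected set that meets $g(U)$ and misses $g(\partial U)$ lies in $g(U)$.

An *affine map* is a graded automorphism followed by a left translation. Dilations are denoted by $\delta_r$. Let $J=\mathbb R^3$, with coordinates $(x,p,y)$ and contact form $dy-p\,dx$. This is $\mathbb H$ in polarized coordinates.

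### Logarithmic coordinates

Off the vertical axis we use a variant of the coordinates of [BFP]:
$$s=\log N,\qquad p=-t/|z|^2,\qquad \theta=\arg z+\tfrac12\arg(|z|^2+it)\pmod{2\pi}.$$
Substituting $|z|^2+it=e^{2s+i\psi}$ and $p=-\tan\psi$ gives
$$\frac{\omega}{2|z|^2}=d\theta-p\,ds,\qquad 
\frac{|dz|^2}{|z|^2}=(1+p^2)\,ds^2+\frac{dp^2}{4(1+p^2)}\quad\text{on }\ker\omega. \tag{1}$$
So $(s,p,\theta)$ gives local contact charts with values in $J$. The metric in (1) is conformal to the standard one, and its area form is $\frac12\,ds\wedge dp$.

Suppose that $f$ is Pansu differentiable at $q$, and that $q$ and $f(q)$ are off the axis. For a coordinate increment $(\Delta s,\Delta p,\Delta\theta)$ at $q$, put
$$v=\Delta\theta-p\,\Delta s-\tfrac12\Delta s\,\Delta p,\qquad \varrho=|\Delta s|+|\Delta p|+|v|^{1/2}.$$
Then $(\Delta s,\Delta p,v)$ are exponential coordinates at $q$. Mark the corresponding quantities in the image by tildes. By the chain rule for Pansu derivatives there is a matrix $A$ such that
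$$(\Delta\tilde s,\Delta\tilde p)=A(\Delta s,\Delta p)+o(\varrho),\qquad \tilde v=\lambda v+o(\varrho^2),\qquad\lambda=\det A. \tag{2}$$
From now on $\lambda(q)$ denotes this determinant. By the formula for the area form, $|\lambda|$ is the product of the singular values of $A$ in the metric (1). If the distortion at $q$ is at most $K$, the operator norm in that metric therefore satisfies
$$\|A\|^2\le K|\lambda|. \tag{3}$$

### Stretch maps

Let $\phi$ be an increasing diffeomorphism of $\mathbb R$ and put $u=\phi'$. The map
$$F_\phi(s,p,\theta)=(\phi(s),\,p/u(s),\,\theta)$$
preserves $d\theta-p\,ds$. With $\xi_u=u|z|^2+it$, it is given by
$$F_\phi(z,t)=\left(e^{\phi-s}\sqrt u\,z\,(\xi_1/\xi_u)^{1/2},\ e^{2\phi}\,t/|\xi_u|\right).$$
Hence it is a smooth contactomorphism of $\mathbb H\setminus\{0\}$, and its horizontal derivative is conformal on the axis. On a ring where $u=1$ it is a dilation.

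In the orthonormal frames of (1), its derivative is triangular, with diagonal entries $\big((u^2+p^2)/(1+p^2)\big)^{\pm1/2}$. Summing the squares of all entries shows that its pointwise distortion $\mathsf K$ satisfies
$$\mathsf K+\mathsf K^{-1}-2=\frac{(1-u^2)^2+p^2(u'/2u)^2}{(1+p^2)(u^2+p^2)}.$$
Consequently, for $0<k<1$,
$$k\le u\le1\ \text{ and }\ |u'|\le2u(1-k^2)\quad\Longrightarrow\quad \mathsf K\le k^{-2}. \tag{4}$$

The radial stretch is $f_k=F_\phi$ with $\phi(s)=ks$, and $f_{1/k}=f_k^{-1}$. Condition (4) allows $u$ to pass between $k$ and $1$ on a bounded interval. Making $u=1$ near $-\infty$ exhibits $f_k$ as a locally uniform limit of smooth $k^{-2}$-qc contactomorphisms of $\mathbb H$. In particular, $f_k$ is approximable.

## 3. A selection theorem

Let $S_\sigma=\{N=e^\sigma\}$. Its *meridian* $M_w$ is the closure of $\{s=\sigma,\ \theta=w\}$, a Legendrian arc joining the two poles.

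Fix a smooth function $\chi:\mathbb R\to[0,1]$ that is positive exactly on $(s_0,s_1)$, and fix $T>0$. For $|a|\le T$ define the Legendrian arc
$$\Lambda_a=\{(x,a\chi'(x),a\chi(x)):s_0\le x\le s_1\}\subset J.$$
These arcs have common endpoints $v_-=(s_0,0,0)$ and $v_+=(s_1,0,0)$. They lie in a box $Q=[s_0,s_1]\times[-C,C]\times[-T,T]$. A contact embedding of $Q$ means a smooth contact embedding of a neighbourhood of $Q$.

**Proposition 3.** Let $G:Q\to\mathbb H$ be a uniform limit of contact embeddings, with $G(v_-)$ and $G(v_+)$ in different components of $\mathbb H\setminus S_\sigma$. Let $a,b:[r_0,r_1]\to[-T,T]$ be continuous and increasing, with $a(r_1)<b(r_0)$. Then there is a monotone function $w:[r_0,r_1]\to\mathbb R$ such that $|w(r_1)-w(r_0)|\le\pi$ and
$$M_{w(r)}\cap G(\Lambda_{a(r)}\cup\Lambda_{b(r)})\ne\emptyset\quad\text{for every }r.$$

We first prove a discrete version, with a plane in place of the sphere.

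### 3.1. Tools

**Isotopy extension.** A coorientation-preserving contact embedding $g:Q\to J$ agrees on $Q$ with the time-one map of a compactly supported contact isotopy of $J$.

This is the contact disc theorem [G, §2.6], whose proof applies to $Q$. After translations, $g$ fixes the centre of $Q$, and the dilations $\delta_r$, $r\le1$, about that point map $Q$ into itself. The family $\delta_r^{-1}g\delta_r$ extends smoothly to $r=0$, where it is a coorientation-preserving affine map. Such maps form a connected group. One then cuts off the contact Hamiltonian of the resulting isotopy.

**Sheaves.** We work in bounded derived categories of sheaves over $\mathbb F=\mathbb Z/2$. For a locally closed set $Z$ and a vector space $V$, let $V_Z$ be the constant sheaf on $Z$ extended by zero. Write $\operatorname{ss}(F)$ for the microsupport of $F$ off the zero section, viewed in the cosphere bundle. Identify $(x,p,y)\in J$ with the codirection $dy-p\,dx$ at $(x,y)\in\mathbb R^2$. We use three known results.

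* **(S1)** [KS, §§5.1–5.4] For smooth $h$, the set $\operatorname{ss}(\mathbb F_{\{y\ge h(x)\}})$ is the 1-jet graph of $h$. In a distinguished triangle, each microsupport lies in the union of the other two. A complex has locally constant cohomology on any open set over which $\operatorname{ss}$ is empty. If $\operatorname{ss}(F)\subset J$ and $\mathcal L=\{x=0\}\subset\mathbb R^2$, then $\operatorname{ss}(F|_{\mathcal L})$ contains only points $(y,+dy)$ with $(0,p,y)\in\operatorname{ss}(F)$ for some $p$.

* **(S2)** [GKS, §3] Let $g$ be the time-one map of a compactly supported contact isotopy of $J$. There is an autoequivalence $\Phi$ of $D^b(\mathbb R^2)$ that preserves compactness of supports and satisfies $\operatorname{ss}(\Phi F)=g(\operatorname{ss}F)$ whenever $\operatorname{ss}F\subset J$.

* **(S3)** Suppose $F\in D^b(\mathbb R)$ has compact support and $\operatorname{ss}F\subset E\times\{+dy\}$, with $E$ finite. Then $F$ is a finite direct sum of objects $V_{[\alpha,\beta)}[d]$, with $\alpha<\beta$ in $E$. A nonzero morphism $V_{[\alpha,\beta)}[d]\to V'_{[\alpha',\beta')}[d']$ exists only if
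$$d'=d,\quad \alpha\le\alpha'<\beta\le\beta',\qquad\text{or}\qquad d'=d+1,\quad \alpha'<\alpha\le\beta'<\beta. \tag{5}$$

Statement (S3) is the interval decomposition for representations of a finite quiver of type $A$, together with the standard computation of morphisms between intervals; see [KS, §8.1] and [KS2]. For such a quiver the decomposition does not require finite-dimensional vector spaces.

### 3.2. Selection on a plane

Fix $-T\le a_0\le\dots\le a_n<b_0\le\dots\le b_n\le T$, and put $\Theta_i=\Lambda_{a_i}\cup\Lambda_{b_i}$.

**Lemma 4.** Let $g:Q\to J$ be a contact embedding, with $g(v_-)$ and $g(v_+)$ on opposite sides of $\{x=0\}$. Let $E_i$ be the set of $y$-coordinates of $g(\Theta_i)\cap\{x=0\}$, and assume that every $E_i\subset(-\pi,\pi)$. Then there is a monotone sequence $w_i\in E_i+2\pi\mathbb Z$ with $|w_n-w_0|\le\pi$.

*Proof.* Composing with $(x,p,y)\mapsto(x,-p,-y)$ if necessary, we may assume that $g$ preserves the coorientation. We may also assume that each $E_i$ is finite. Indeed, by Sard's theorem this holds after arbitrarily small translations in $x$, and the conclusion passes to the limit by compactness. Extend $g$ by isotopy extension, and let $\Phi$ be given by (S2).

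*Step 1: a chain of sheaves.* Put
$$X_i=\mathbb F_{\{a_i\chi(x)\le y<b_i\chi(x)\}}=\ker\big(\mathbb F_{\{y\ge a_i\chi\}}\to\mathbb F_{\{y\ge b_i\chi\}}\big).$$
This sheaf has compact support, and $\operatorname{ss}X_i\subset\Theta_i$ by (S1). Restriction maps induce morphisms $X_0\to X_1\to\dots\to X_n$.

Their composite $u$ is the identity on stalks in the overlap $\{a_n\chi\le y<b_0\chi\}$, which is nonempty and connected. Any morphism $X_0\to X_n$ is a constant scalar on the overlap and vanishes on all other stalks. Hence $\operatorname{Hom}(X_0,X_n)=\{0,u\}$. With $F_i=\Phi X_i$ and $\tilde u=\Phi u\neq0$, we get
$$\operatorname{Hom}(F_0,F_n)=\{0,\tilde u\}. \tag{6}$$

*Step 2: $\tilde u$ is nonzero on each side of $\mathcal L$.* Let $\zeta(x)=\zeta_0((x-s_0)/\epsilon)$, where $\zeta_0$ is a compactly supported cutoff with values in $[0,1]$, equal to $1$ near $0$. Put
$$Z=\mathbb F_{\{a_0\chi\le y<a_0\chi+(b_0-a_0)\zeta\chi\}}.$$
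This is a subsheaf of $X_0$ that equals $X_0$ near $(s_0,0)$. So the composite $Z\to X_0\to X_n$ is nonzero.

Since $\chi$ is flat at $s_0$, the set $\operatorname{ss}Z$ shrinks to $v_-$ as $\epsilon\to0$. For small $\epsilon$, therefore, $\operatorname{ss}(\Phi Z)$ lies over a closed disc contained in the open half-plane $U_-$ on the side of $g(v_-)$. Outside this disc $\Phi Z$ is locally constant, and it has compact support. Hence it is supported in the disc.

It follows that a morphism out of $\Phi Z$ is determined by its restriction to $U_-$. As $\Phi Z\to F_0\to F_n$ is nonzero, we get $\tilde u|_{U_-}\ne0$. The same argument at $v_+$ applies to the other half-plane.

*Step 3: $\tilde u|_{\mathcal L}\ne0$.* Let $C_\pm$ be the two closed half-planes. Apply $\operatorname{Hom}(F_0,\cdot)$ to the Mayer–Vietoris triangle
$$F_n\to(F_n)_{C_-}\oplus(F_n)_{C_+}\to(F_n)_{\mathcal L}\xrightarrow{+1}.$$
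By adjunction we obtain an exact sequence
$$\operatorname{Hom}(F_0,F_n)\to\bigoplus_\pm\operatorname{Hom}(F_0|_{C_\pm},F_n|_{C_\pm})\to\operatorname{Hom}(F_0|_{\mathcal L},F_n|_{\mathcal L}).$$
If $\tilde u|_{\mathcal L}=0$, then $(\tilde u|_{C_-},0)$ comes from a global morphism. By (6) that morphism is $0$ or $\tilde u$. Both cases contradict Step 2.

*Step 4: the sequence.* By (S1) and (S3), each $F_i|_{\mathcal L}$ is a sum of shifted interval sheaves with endpoints in $E_i$. Expand the nonzero composite $F_0|_{\mathcal L}\to\dots\to F_n|_{\mathcal L}$ in matrix components. Some chain of summands, with intervals $[\alpha_i,\beta_i)$ and shifts $d_i$, has nonzero composite.

Condition (5) applies to consecutive summands, and also to the first and last. Thus $d_i$ is either constant or increases exactly once.

If $d_i$ is constant, then $(\alpha_i)$ and $(\beta_i)$ are nondecreasing and $\alpha_n<\beta_0$. Their total increments add up to less than $\beta_n-\alpha_0<2\pi$.

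If $d_{j+1}=d_j+1$, consider instead the two sequences
$$\alpha_0,\dots,\alpha_j,\ \beta_{j+1},\dots,\beta_n\qquad\text{and}\qquad\beta_0,\dots,\beta_j,\ \alpha_{j+1}+2\pi,\dots,\alpha_n+2\pi.$$
They are nondecreasing, by (5) and because $E_i\subset(-\pi,\pi)$. Their total increments add up to $2\pi+(\alpha_n-\alpha_0)+(\beta_n-\beta_0)$. This is less than $2\pi$, by (5) for the first and last summands.

In either case one of the two sequences has total increment at most $\pi$. ∎

### 3.3. Proof of Proposition 3

After a dilation, $\sigma=0$. With $\xi=|z|^2-it$, the Cayley transform
$$(z_1,z_2)=\left(\frac{2z}{\xi+1},\ \frac{\xi-1}{\xi+1}\right)$$
is a contact embedding of $\mathbb H$ into $S^3\subset\mathbb C^2$. Write $z_j=x_j+iy_j$, and use the contact form $\omega_0=\sum(x_j\,dy_j-y_j\,dx_j)$.

The sphere $S_0$ becomes $S=\{x_2=0\}$, and $M_w$ becomes the closure of $S\cap\{\arg z_1=w\}$. Let $D=\{y_1=0,\ x_1\le0\}\subset S^3$, so that $D\cap S=M_\pi$.

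Define $\kappa:S^3\setminus D\to J$ by
$$x+\tfrac i2p=\frac{z_2}{|z_1|},\qquad y=\arg z_1+\tfrac12xp,\qquad \arg z_1\in(-\pi,\pi).$$
This is an embedding, and $\kappa^*(dy-p\,dx)=\omega_0/|z_1|^2$. The coordinate $x$ has the sign of $x_2$, and $y=\arg z_1$ on $S$.

Let $g:Q\to S^3$ be a contact embedding with $g(v_\pm)$ on opposite sides of $S$. Suppose that the finite graph $\Gamma=g(\bigcup_i\Theta_i)$ misses $M_\pi$.

*Claim.* After composing $g$ with a contactomorphism of $S^3$, we may assume that $g(Q)\cap D=\emptyset$, without changing the sets $g(\Theta_i)\cap S$ or the sides on which $g(v_\pm)$ lie.

To prove this, consider the contact flow with Hamiltonian $\zeta y_1$, where $\zeta\ge0$ is smooth. It preserves $\{y_1=0\}$, and on that set it is given by
$$\dot x_1=-\tfrac12\zeta\,(1-x_1^2),\qquad \dot z_2=\tfrac12\zeta\,x_1z_2.$$
So $D$ is forward invariant, and $|x_2|$ is nonincreasing along orbits in $D$. We make three modifications.

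1. Take $\zeta=x_2^2$. The flow fixes $S$ pointwise and preserves its two sides. On $D\cap\{|x_2|\ge\epsilon\}$ we have $\dot x_1\le-\epsilon^4/2$. Hence a map of this flow carries $D$ into $D\cap\{|x_2|\le\epsilon\}$, which misses $\Gamma$ for small $\epsilon$. Compose $g$ with the inverse of that map. The new graph, again called $\Gamma$, misses $D$.

2. Compactly supported contactomorphisms act transitively on the connected manifold $S^3\setminus\Gamma$. Composing with one, we arrange that the point $(-1,0)\in D$ is not in $g(Q)$.

3. Take $\zeta=1$ on $D$ and $\zeta=0$ near $\Gamma$. This flow fixes $\Gamma$ and contracts $D$ uniformly to $(-1,0)$, so it eventually moves $D$ off $g(Q)$. Compose $g$ with the inverse of such a map.

This proves the claim. Lemma 4 now applies to $\kappa\circ g$. For the original $g$, it gives a monotone sequence $w_i$ with $|w_n-w_0|\le\pi$ and $M_{w_i}\cap g(\Theta_i)\ne\emptyset$.

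Finally, divide $[r_0,r_1]$ into $n$ equal parts, and let $a_i,b_i$ be the values of $a,b$ at the division points. Choose contact embeddings $g_n\to G$. Composing $g_n$ with a small generic element of $U(2)$ makes its graph miss $M_\pi$, since both sets are one-dimensional.

Normalize the resulting sequences so that $w_0\in[0,2\pi]$, and regard them as monotone step functions on $[r_0,r_1]$. By Helly's theorem a subsequence converges pointwise to a monotone function $w$. The bound on the increment persists, and so does the intersection property, by compactness of $Q$. ∎

## 4. The length–area argument

### Proof of Theorem A

We may assume that $\sigma_0<\sigma_1$. By (Q1) there is a Borel set of full measure of *good* points $q$, at which $f$ is Pansu differentiable with distortion at most $K$, and for which $q$ and $f(q)$ are off the axis.

For $c\in\mathbb R$, the surface $\{p=c\}$ is foliated by the Legendrian curves
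$$\ell_\vartheta(s)=(s,\,c,\,\vartheta+cs),\qquad s_0\le s\le s_1,\quad \vartheta\in\mathbb R/2\pi\mathbb Z.$$
By (Q1) and Fubini's theorem, almost every $c$ has the following property: for a.e. $\vartheta$, the map $f$ is absolutely continuous on $\ell_\vartheta$, and almost every point of $\ell_\vartheta$ is good. Fix such a $c$, and put
$$K_c=K(1+c^2),\qquad h_\vartheta=\log N\circ f\circ\ell_\vartheta.$$
In the metric (1) the leaves have speed $\sqrt{1+c^2}$, and $ds$ has norm at most $1$. So (3) gives
$$h_\vartheta'(s)^2\le K_c\,|\lambda(\ell_\vartheta(s))|\quad\text{at good points.} \tag{7}$$

*Step 1: length.* For $\sigma\in(\sigma_0,\sigma_1)$, call $(\vartheta,\sigma)$ *regular* if every solution $s$ of $h_\vartheta(s)=\sigma$ gives a good point and has $h_\vartheta'(s)\ne0$.

For a.e. $\vartheta$, the function $h_\vartheta$ is locally absolutely continuous where it is finite. It therefore maps null sets, and the set $\{h_\vartheta'=0\}$, to null sets. The irregular pairs form a continuous image of a Borel set, so they form a measurable set. By Fubini's theorem, almost every pair is regular.

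At a regular pair the solution set is nonempty, compact and discrete, hence finite. The measurable function
$$\tau(\vartheta,\sigma)=\liminf_{n\to\infty}\ \frac n2\,\big|\{s:|h_\vartheta(s)-\sigma|<1/n\}\big|$$
then equals $\sum_{h_\vartheta(s)=\sigma}|h_\vartheta'(s)|^{-1}$, which lies in $(0,\infty)$. Fatou's lemma gives
$$\int_{\sigma_0}^{\sigma_1}\tau(\vartheta,\sigma)\,d\sigma\le s_1-s_0. \tag{8}$$

*Step 2: area.* Fix $\sigma$ such that $(\vartheta,\sigma)$ is regular for a.e. $\vartheta$. We claim that
$$\int_{-\pi}^{\pi}\frac{d\vartheta}{K_c\,\tau(\vartheta,\sigma)^2}\le2\pi. \tag{9}$$

Let $m(\vartheta)$ be the minimum of the integrand and an arbitrary positive constant. By monotone convergence it suffices to prove that $I:=\int m\le2\pi$. For a regular pair, (7) gives
$$0<m(\vartheta)\le|\lambda(q)|\quad\text{for every }q\in\ell_\vartheta\cap f^{-1}(S_\sigma). \tag{10}$$

The function $\mu(\vartheta)=\int_{-\pi}^\vartheta m$ is Lipschitz and strictly increasing. For small $\epsilon>0$ define
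$$a(r)=\mu^{-1}(r),\qquad b(r)=\mu^{-1}(r+I/2),\qquad \epsilon\le r\le I/2-\epsilon.$$
These functions take values in $[-T,T]$ for some $T<\pi$.

Choose $\chi$ as in §3, equal to $1$ on an open interval containing the $s$-coordinates of all points of the ring that $f$ maps to $S_\sigma$. This is possible by the boundary hypotheses. In logarithmic coordinates,
$$\iota(x,p,y)=(x,\ p+c,\ y+cx)$$
is a contact embedding of $Q$ into the closed ring. The map $G=f\circ\iota$ satisfies the hypotheses of Proposition 3, and
$$G(\Lambda_\vartheta)\cap S_\sigma=f(\ell_\vartheta)\cap S_\sigma\qquad(|\vartheta|\le T).$$
Let $w$ be the monotone function given by that proposition. We show that $|w'|\ge1$ a.e.

Since $\mu$ maps null sets to null sets, almost every $r$ has the following properties:

* the pairs $(a(r),\sigma)$ and $(b(r),\sigma)$ are regular;
* $a'(r)=1/m(a(r))$ and $b'(r)=1/m(b(r))$;
* $w$ is differentiable at $r$.

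Fix such an $r$, and let $r_j\to r$ with $r_j\ne r$. Pass to a subsequence and, if necessary, exchange the names $a$ and $b$. Then there are points $q_j\in\ell_{a(r_j)}$ with $f(q_j)\in M_{w(r_j)}$, converging to a point $q\in\ell_{a(r)}$. We have $f(q)\in M_{w(r)}$. By regularity, $q$ is good and the derivative $h'$ along its leaf is nonzero. In particular, $f(q)$ is off the axis.

Apply (2) to the increment from $q$ to $q_j$. For large $j$,
$$\Delta p=0,\qquad v=a(r_j)-a(r),\qquad \Delta\tilde s=0,\qquad \tilde v=w(r_j)-w(r).$$
The first equation of (2) gives $0=h'\Delta s+o(\varrho)$. So $\Delta s=o(\varrho)$, and hence $\varrho^2=O(|v|)$. The second equation then gives $\tilde v/v\to\lambda(q)$. By (10),
$$|w'(r)|=|\lambda(q)|\,a'(r)\ge1.$$

Since $w$ is monotone, $I/2-2\epsilon\le\int|w'|\le\pi$. Letting $\epsilon\to0$ proves (9).

*Step 3: conclusion.* By Jensen's inequality for $\tau\mapsto\tau^{-2}$, inequality (9) implies
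$$\int_{-\pi}^\pi\tau(\vartheta,\sigma)\,d\vartheta\ge\frac{2\pi}{\sqrt{K_c}}\quad\text{for a.e. }\sigma\in(\sigma_0,\sigma_1).$$
Integrating in $\sigma$ and using (8), we get $\sigma_1-\sigma_0\le\sqrt{K_c}\,(s_1-s_0)$. Let $c\to0$ through admissible values. ∎

The corollaries also use Theorem B, whose proof in §5 is independent of §§3–4.

### Proof of Corollary 1

If $f$ exchanges the two ends of the ring, compose it with a conformal inversion that exchanges them back. Apply Theorem A to closed rings exhausting $\mathcal R(L)$. This gives $k\le\sqrt K$. The same argument for $f^{-1}$ gives $1/k\le\sqrt K$. By §2, $f_k$ attains the bound.

If $\max(k^2,k^{-2})\le K_0$, any competitor with smaller distortion would be approximable by Theorem B. So no such competitor exists. ∎

### Proof of Corollary 2

By Theorem B, $f^{-1}$ is approximable. After left translations, $q=f(q)=0$. By (Q2) there is $H=H(K)\ge1$ such that, for $y,y'\in\overline B(0,\rho)$,
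$$N(f(y))\le N(f(y'))\quad\Longrightarrow\quad N(y)\le H\,N(y').$$
Let $q'\ne0$, and put $a=N(f(q'))$ and $b=\min_{N=\rho}N\circ f$. Note that $a,b\le\operatorname{diam}f(B(0,\rho))$.

If $a\ge b$, then $N(q')\ge\rho/H$ and the estimate is immediate.

Suppose $a<b$. By (D), $f^{-1}$ maps $\overline B(0,b)$ into $\overline B(0,\rho)$. We have $N\circ f^{-1}\le HN(q')$ on $\{N=a\}$, and $N\circ f^{-1}\ge\rho/H$ on $\{N=b\}$. Theorem A gives
$$\frac{\rho}{H^2N(q')}\le\Big(\frac ba\Big)^{\sqrt K},\qquad\text{that is,}\qquad a\le b\,\Big(\frac{H^2N(q')}{\rho}\Big)^{1/\sqrt K}.$$

The map $f_k$ with $k=K^{-1/2}$ shows that the exponent is sharp. ∎

## 5. Smoothing: proof of Theorem B

Closure under composition and limits is immediate. For inverses, let $E\subset f(\Omega)$ be compact, and choose an open set $U$ with $f^{-1}(E)\subset U\Subset\Omega$. If $g_n\to f$ uniformly on $\overline U$, then $E\subset g_n(U)$ for large $n$ by (D). Moreover $g_n^{-1}\to f^{-1}$ uniformly on $E$.

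For the remaining assertions we glue affine approximations together. We use the standard generating function of a contact map near the identity. The gluing proceeds one colour at a time, as in the Euclidean constructions of Carleson and of Tukia and Väisälä.

Below, $o(1)$ denotes a quantity that tends to zero in every $C^m$ norm, uniformly in all choices, as a parameter $\epsilon$ tends to zero.

**Lemma 5.** Fix $\gamma>0$ and a bounded subset of $J$. Let $U$ be any open subset of it, and let $U_\gamma$ consist of the points at Euclidean distance more than $\gamma$ from $J\setminus U$. If $h:U\to J$ is a smooth contact map with $h=\mathrm{id}+o(1)$, then for small $\epsilon$ there is a contactomorphism $\hat h=\mathrm{id}+o(1)$ of $J$ that equals $h$ on $U_\gamma$ and the identity outside $U$.

*Proof.* Write $h=(X,P,Y)$ and $dY-P\,dX=\lambda(dy-p\,dx)$. The map $(x,p,y)\mapsto(x,P,y)$ is $\mathrm{id}+o(1)$. So it embeds $U_{\gamma/8}$, and by (D) the image contains $U_{\gamma/4}$. On that image define
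$$u(x,P,y)=Y-y-P(X-x).$$
Then $u=o(1)$ and $du=(\lambda-1)\,dy+(P-\lambda p)\,dx+(x-X)\,dP$. Hence
$$p=\frac{P-u_x}{1+u_y},\qquad X=x-u_P,\qquad Y=y+u-Pu_P. \tag{11}$$

Conversely, let $u=o(1)$ be any function with compact support in $U$, and define $p,X,Y$ by (11). The maps $(x,P,y)\mapsto(x,p,y)$ and $(x,P,y)\mapsto(X,P,Y)$ are small compactly supported perturbations of the identity, hence diffeomorphisms. They satisfy $dY-P\,dX=(1+u_y)(dy-p\,dx)$, so they define a contactomorphism.

Apply this to $\zeta u$, where $\zeta=1$ on $U_{\gamma/2}$, the support of $\zeta$ lies in $U_{\gamma/3}$, and the derivatives of $\zeta$ are bounded in terms of $\gamma$. ∎

Call an embedding $f$ *$\epsilon$-flat* if for each compact set $E$ in its domain, all sufficiently small $\delta>0$, and every $q\in E$, there is an affine map $A$ with
$$d(A^{-1}f(y),y)\le\epsilon\delta\quad\text{for all }y\in B(q,20\delta).$$

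**Lemma 6.** There is $\epsilon_0>0$ such that every $\epsilon_0$-flat embedding is approximable.

*Proof.* Let $f$ be $\epsilon$-flat. Fix $E$ and a small $\delta$. Choose a maximal $\delta$-separated set $\{q_i\}\subset E$, with corresponding affine maps $A_i$. Rescale so that $\delta=1$. All $C^m$ estimates near $q_i$ are made after conjugating by the left translation that takes $q_i$ to $0$.

If $d(q_i,q_j)\le13$, then by (D) the affine map $A_j^{-1}A_i$ moves the points of $B(q_i,1/2)$ by at most $2\epsilon$. Affine maps are polynomials of bounded degree. Therefore
$$A_j^{-1}A_i=\mathrm{id}+o(1)\quad\text{on bounded sets.} \tag{12}$$

Colour the points $q_i$ with colours $1,\dots,n$ so that points of the same colour are at distance at least $10$. By the doubling property, $n$ can be taken to be an absolute constant. Put
$$r_l=3-l/n,\qquad U^l=\bigcup_{\operatorname{colour}(q_i)\le l}B(q_i,r_l).$$
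Starting from $U^0=\emptyset$, we construct contact immersions $g_l$ on $U^l$ such that
$$A_j^{-1}g_l=\mathrm{id}+o(1)\quad\text{on }U^l\cap B(q_j,10),\ \text{for every }j. \tag{13}$$

Given $g_l$, let $V$ be the union of the balls $B(q_j,r_{l+1})$ of colour at most $l$. For each $q_i$ of colour $l+1$, apply Lemma 5 to $h=A_i^{-1}g_l$ on $U=U^l\cap B(q_i,10)$. Points of $V\cap B(q_i,3)$ have distance at least $1/n$ from the complement of $U$. So with an absolute $\gamma$ we obtain $\hat h_i=\mathrm{id}+o(1)$ that agrees with $h$ on $V\cap B(q_i,3)$.

Define $g_{l+1}=g_l$ on $V$, and $g_{l+1}=A_i\hat h_i$ on $B(q_i,r_{l+1})$. The new balls are pairwise disjoint, and the two definitions agree on overlaps. Property (13) persists by (12). There are only $n$ steps, so the construction succeeds for all $\epsilon$ below an absolute constant.

Let $g=g_n$, and let $y\in B(q_i,1)$. For small $\epsilon$, (13) and (D) give
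$$A_i^{-1}g(y)\in B(y,1/20)\subset A_i^{-1}f(B(y,1/10)).$$
Thus
$$g(y)\in f(B(y,1/10)). \tag{14}$$

Suppose that $g(y)=g(y')$ with $y'\in\bigcup_jB(q_j,1)$. By (14) and the injectivity of $f$, we have $d(y,y')<1/5$. Both points then lie in the Euclidean convex set $B(q_i,2)$, on which $A_i^{-1}g$ is $C^1$-close to the identity. So $y=y'$.

Hence $g$ is a contact embedding of $\bigcup_jB(q_j,1)\supset E$. In the original scale, (14) reads $g(y)\in f(B(y,\delta/10))$. So $g\to f$ uniformly on $E$ as $\delta\to0$. ∎

A $C^2$ contact diffeomorphism is $\epsilon_0$-flat. Indeed, by Taylor's formula its rescalings converge to its Pansu derivative locally uniformly in the base point.

It remains to show that every $K$-qc map with $K$ close to $1$ is $\epsilon_0$-flat. By scaling, it suffices to find $n>20$ with the following property: for every $(1+1/n)$-qc embedding $f$ of $B(0,n)$ there is a similarity $A$ such that $A^{-1}f$ is $\epsilon_0$-close to the identity on $B(0,20)$.

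If there is no such $n$, take a sequence of counterexamples $f^{(n)}$, normalized by $f^{(n)}(0)=0$ and $N(f^{(n)}(1,0))=1$. By (Q2) a subsequence converges locally uniformly to a $1$-qc embedding of $\mathbb H$. By (Q3) the limit is a similarity, which is a contradiction. This proves Theorem B. ∎

## 6. Higher integrability: proof of Theorem C

Put $k=K^{-1/2}$ and $\nu_0=4/(1-k)$. The stretch $f_k$ is conformal on the vertical axis. This leaves room to insert further stretches there without increasing the maximal distortion.

*Step 1: a local modification.* Let $e=(0,1)$. There is a similarity $A$ such that the rescalings $h$ of $A^{-1}f_k$ at $e$ converge to the identity in $C^\infty$ on bounded sets. Apply Lemma 5 to $h$ on $B(0,3)\setminus\overline B(0,1)$. The resulting map $\hat h$ equals $h$ near $\partial B(0,2)$, equals the identity on $B(0,1)$, and has distortion arbitrarily close to $1$.

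Replace $h$ by $\hat h$ on $B(0,2)$. This changes $f_k$ only in a small ball about $e$, which we take inside $\{2^{-1/2}<N<2^{1/2}\}$. The modified map is still a $K$-qc homeomorphism, smooth off the origin, and it is a similarity on a smaller ball about $e$.

*Step 2: a building block.* Choose $\phi$ satisfying (4) such that

* $\phi'=k$ on $[-n-1,1]$;
* $\phi'=1$ near $-\infty$;
* $\phi(s)=s$ for large $s$;
* the restriction of $\phi$ to $[0,\infty)$ does not depend on $n$.

Then $F_\phi$ is a smooth $K$-qc map, compactly supported in a ball $B=B(0,R)$ independent of $n$. On the ring $-n-1\le s\le1$ it is $f_k$ followed by a fixed dilation.

Since $f_k\delta_r=\delta_{r^k}f_k$, we can make rescaled copies of the modification of Step 1 at the points $\delta_{2^{-j}}e$, for $0\le j<n$. We obtain a smooth $K$-qc map $F$, compactly supported in $B$, and disjoint balls $B_j\subset B$ of radii $r_jR$, such that $F$ is a similarity of ratio $\kappa_j$ on $B_j$. Here
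$$r_j=c_1\,2^{-j},\qquad \kappa_j=c_2\,2^{j(1-k)},$$
with $c_1,c_2>0$ independent of $j$ and $n$.

The number $r_j^4\kappa_j^{\nu_0}=c_1^4c_2^{\nu_0}$ does not depend on $j$. Choose $n\ge2$ large, and then $\nu<\nu_0$ close to $\nu_0$, so that
$$\sum_{j=0}^{n-1}r_j^4\kappa_j^{\nu}>1. \tag{15}$$

*Step 3: iteration.* Let $T_j$ be a similarity of $B$ onto $B_j$. Put $F_0=\mathrm{id}$, and define
$$F_{m+1}=F\circ T_j\circ F_m\circ T_j^{-1}\ \text{ on }B_j,\qquad F_{m+1}=F\ \text{ elsewhere.}$$
Each $F_m$ is a smooth $K$-qc homeomorphism, compactly supported in $B$.

The sets $F(B_j)$ are disjoint balls in $B$ of radii $\kappa_jr_jR$, so $\max_j\kappa_jr_j<1$. The uniform distances between consecutive maps $F_m$ therefore decrease geometrically. By (Q2) the limit $f$ is a $K$-qc homeomorphism, and it is the identity outside $B$.

On $B_j$ we have $f=F\circ T_j\circ f\circ T_j^{-1}$. Hence
$$\int_B|D_Hf|^\nu\ \ge\ \Big(\sum_jr_j^4\kappa_j^\nu\Big)\int_B|D_Hf|^\nu.$$
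The integral is positive, so by (15) it is infinite. ∎
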